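# Rationality and undecidability in the first-order theory of Cremona groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we give a sentence of group theory which holds in $\mathrm{Bir}(X)$ exactly when $X$ is rational of dimension $n$. Here $X$ is a variety of arbitrary dimension over an algebraically closed field of characteristic zero. More generally, one sentence determines any variety $Y\times\mathbb P^2$, up to birational maps and field automorphisms. We classify the Cremona groups of rank at least two in characteristic zero up to elementary equivalence. We also show that no algorithm decides whether a finitely presented group acts non-trivially on $\mathbb P^n$ by birational transformations.

*2020 Mathematics Subject Classification: 14E07, 14E08, 03C60, 20F10.*

## 1. Introduction

A space can often be recovered from its group of transformations. Whittaker and Filipkiewicz proved this for homeomorphisms and diffeomorphisms of manifolds ([Wh, Fi]). Sometimes much less is needed, namely the *first-order theory* of the group: the sentences it satisfies which are built from equations, connectives and quantifiers over its elements. Two groups with the same theory are called *elementarily equivalent*. Mal'cev classified the general linear groups up to elementary equivalence ([Mal]). Kim, Koberda and de la Nuez González showed that a compact connected manifold is determined by one sentence about its homeomorphism group ([KKN]).

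We settle the corresponding problem for birational transformations. All fields have characteristic zero and all varieties are geometrically integral. We write $\mathrm{Bir}(X)$ for the group of birational transformations of $X$ over its ground field, $\mathrm{Cr}_n(k)=\mathrm{Bir}(\mathbb P^n_k)$ for the Cremona group, and $\mathrm C(g)$ for the centraliser of $g$.

Let us recall what is known. If a complex variety $X$ of dimension at most $n$ satisfies $\mathrm{Bir}(X)\simeq\mathrm{Cr}_n(\mathbb C)$, then $X$ is rational ([Ca, CX]). Regeta, Urech and van Santen removed the bound on the dimension. They also proved that an isomorphism $\mathrm{Bir}(X)\simeq\mathrm{Bir}(Y\times\mathbb P^1)$ forces $X$ to be ruled ([RUS]). Their proofs obtain algebraic families of transformations from the uncountability of certain subgroups, and no first-order sentence can express uncountability. Nevertheless:

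**Theorem A.** *For every $n\ge2$ there is a sentence $\Phi_n$ with the following property. If $X$ is a variety of any dimension over an algebraically closed field, then $\mathrm{Bir}(X)$ satisfies $\Phi_n$ if and only if $X$ is birational to $\mathbb P^n$.*

**Theorem B.** *Let $Y$ be a variety over an algebraically closed field $k$. There is a sentence $\Phi_Y$ such that, for every $k$-variety $X$, the group $\mathrm{Bir}(X)$ satisfies $\Phi_Y$ if and only if $X$ is birational to $Y^\sigma\times\mathbb P^2$ for some $\sigma\in\mathrm{Aut}(k)$.*

It is asked in [RUS] whether the group encodes stable rationality, unirationality or rational connectedness. For the varieties $Y\times\mathbb P^2$, its first-order theory already encodes all three.

We then let the field vary. The *weak second-order theory* of a field $k$ is obtained by also allowing quantifiers over finite subsets of $k,k^2,k^3,\dots$

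**Theorem C.** *Let $n,m\ge2$. The groups $\mathrm{Cr}_n(k)$ and $\mathrm{Cr}_m(l)$ are elementarily equivalent if and only if $n=m$ and the fields $k,l$ have the same weak second-order theory.*

Finitely generated subgroups of Cremona groups have a solvable word problem ([Co]). Hilbert's tenth problem for Cremona groups, however, has a negative answer.

**Theorem D.** *Fix $n\ge2$ and a field $k$. No algorithm decides*

1. *whether a finite system of equations with coefficients in $\mathrm{PGL}_{n+1}(\mathbb Z)$ has a solution in $\mathrm{Cr}_n(k)$;*
2. *whether a finitely presented group has a non-trivial homomorphism to $\mathrm{Cr}_n(k)$.*

The main task is to recognise a translation without knowing $\dim X$. We first bound the degree growth of abelian groups by an exponent independent of their rank (§3). This gives a criterion for a map to be a translation (§4). The centraliser of a translation contains a function field, in which difference equations define the integers and the polynomials (§5). The theorems are proved in §6 and §7, and collected in a table in §8.

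## 2. Some reminders

### 2.1. Degrees

Let $X$ be smooth and projective of dimension $d$, with a very ample divisor $H$. For $g_1,\dots,g_d\in\mathrm{Bir}(X)$ put
$$\langle g_1,\dots,g_d\rangle=g_1^*H\cdots g_d^*H,\qquad \deg g=\langle g,\mathrm{id},\dots,\mathrm{id}\rangle,$$
the product being computed on a common resolution. These are positive integers, and the first does not change when every $g_i$ is replaced by $g_ih$. Siu's inequality gives a constant $C$ such that (see [Da])
$$\deg gh\le C\deg g\deg h,\qquad \deg g^{-1}\le C(\deg g)^{d-1},\qquad \langle g_1,\dots,g_d\rangle\le C\prod_i\deg g_i.\tag{2.1}$$
A change of model or of $H$ alters degrees by a bounded factor. The dynamical degree $\lambda(g)=\lim(\deg g^m)^{1/m}$ is a conjugacy invariant, and $\lambda(gh)\le\lambda(g)\lambda(h)$ when $g$ and $h$ commute.

### 2.2. Linear groups

In homogeneous coordinates $(x_0:\dots:x_n)$, let $e_{ij}(a)$ be the elementary matrix $x_i\mapsto x_i+ax_j$, and put $e_{ij}=e_{ij}(1)$. We use the chart $x_0=1$, with $x=x_1$ and $y=x_2$. In $\mathrm{SL}_3$ put
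$$s_a=\mathrm{diag}(a^{-1},a^2,a^{-1}),\qquad s'_a=\mathrm{diag}(a^{-1},a^{-1},a^2).$$
These matrices act as $(a^3x,y)$ and $(x,a^3y)$.

For $q\ge2$, the group $\Gamma_q=\mathrm{SL}_3(\mathbb Z[1/q])$ has Kazhdan's property (T). By the normal subgroup theorem, a homomorphism defined on a finite index subgroup $\Gamma'\subset\Gamma_q$ is injective or has finite image ([Mar]).

The group $\Gamma'$ is not abelian, and it contains a copy of $\mathbb Z[1/q]$. Since abelian subgroups of $\mathrm{GL}_N(\mathbb Z)$ are finitely generated, we obtain:

**(F)** *Every homomorphism from $\Gamma'$ to an abelian group, or to the automorphism group of a finitely generated abelian group, has finite image.*

## 3. Degree growth in abelian groups

Hu proved that the degrees of the iterates of one map cannot grow both subexponentially and superpolynomially ([Hu]). The Ptolemy inequality for mixed intersection numbers was applied to degree growth by Hu and Jiang ([HJ]). We need a bound for commuting families, with an exponent that does not depend on the number of maps.

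### 3.1. An exchange inequality

The next lemma is a quantitative form of the relation between volume polynomials and valuated matroids found in [BH].

**Lemma 3.1.** *There is a constant $\kappa=\kappa(d)$ with the following property. Let $2d$ big and nef divisors on a projective variety of dimension $d$ be indexed by $I\sqcup I'$, where $|I|=|I'|=d$. For a set $S$ of $d$ indices, let $f(S)$ be the logarithm of the corresponding intersection number. Then for every $Q\subset I'$ there is $B\subset I$ with $|B|=|Q|$ and*
$$f(I)+f(I')\le f\big((I\setminus B)\cup Q\big)+f\big((I'\setminus Q)\cup B\big)+\kappa.$$

*Proof.* The case $d=1$ is trivial. Fix a set $R$ of $d-2$ indices, and write $(ab)$ for the product of two classes $a,b$ with the divisors of $R$. The Hodge index theorem gives $(ab)(hh)\le2(ah)(bh)$ for big and nef classes.

Take four of the remaining divisors $a,b,c,e$, and put $h=c+\theta e$ with $\theta=(ac)/(ae)$. Since $(hh)\ge2\theta(ce)$, we get $(ab)(ce)\le2(ac)(be)+2(ae)(bc)$. Hence
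$$f(Rab)+f(Rce)\le\max\{f(Rac)+f(Rbe),\ f(Rae)+f(Rbc)\}+\log4.\tag{3.1}$$

In each of these inequalities choose a term realising the maximum. This gives a linear system satisfied by $f$, one of finitely many for a given $d$. By Hoffman's error bound ([Ho]), $f$ lies at a distance bounded in terms of $d$ from a solution $f_0$ of the same system with $\log4$ replaced by $0$.

A real function on the $d$-element subsets which satisfies (3.1) without error term is a valuated matroid, by the local exchange theorem ([Mu1, Chapter 5]). Valuated matroids satisfy the inequality of the lemma with $\kappa=0$ ([Mu2, Theorem 2.3]). Apply this to $f_0$. ∎

### 3.2. A bound independent of the rank

**Proposition 3.2.** *There is a constant $\alpha=\alpha(d)$ with the following property. Let $g_1,\dots,g_r\in\mathrm{Bir}(X)$ commute and satisfy $\lambda(g_j)=1$, where $\dim X=d$. Then, for some constant $C$,*
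$$\deg(g_1^{m_1}\cdots g_r^{m_r})\le C\,(1+|m_1|+\dots+|m_r|)^\alpha\qquad\text{for all }m\in\mathbb Z^r.$$

*Proof.* We may assume $d\ge2$. Write $g^m$ for the product above and $|m|$ for the $\ell^1$-norm. For $I=(a_1,\dots,a_d)\in(\mathbb Z^r)^d$ put
$$f(I)=\log\langle g^{a_1},\dots,g^{a_d}\rangle,\qquad W(I)=\sum_{i<j}|a_i-a_j|.$$
Both functions are invariant under simultaneous translation of the $a_i$. By (2.1), $f=o(W)$ as $W\to\infty$. Set $c=2^{-d-3}d^{-5}$.

*Claim. If $W=W(I)\ge r/c$, there are tuples $I_1,I_2$ such that, with $W_i=W(I_i)$,*
$$2f(I)\le f(I_1)+f(I_2)+\kappa,\qquad W_1+W_2\le2W,\qquad \min(W_1,W_2)\le(1-c)W.$$

For each $s\le r$, order the $s$-th coordinates of the $a_i$ and choose a largest gap between consecutive values. Let $\gamma_s$ be its length and $Q_s\subset\{1,\dots,d\}$ the set of indices above it. The contribution $W^s(I)$ of this coordinate to $W$ is at most $d^3\gamma_s$. So there is a non-empty proper subset $Q$ such that, for $S=\{s\mid\gamma_s>0,\ Q_s=Q\}$,
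$$\gamma:=\sum_{s\in S}\gamma_s\ge 2^{-d}d^{-3}W.$$
Define $m\in\mathbb Z^r$ by $m_s=\lfloor\gamma_s/(4d^2)\rfloor$ for $s\in S$, and $m_s=0$ otherwise. Then $|m|\ge2cW-r\ge cW$.

Apply Lemma 3.1 to $I$ and $I'=I+m$. We get a set of indices $B$, with $|B|=|Q|$, such that the first inequality of the claim holds for
$$I_1=(a_i)_{i\notin B}\cup(a_i+m)_{i\in Q},\qquad I_2=(a_i+m)_{i\notin Q}\cup(a_i)_{i\in B}.$$

*Case where $B=Q$.* The chosen gaps are widened by $m_s$ in $I_1$ and narrowed by $m_s$ in $I_2$. Thus $W_1,W_2=W\pm|Q|(d-|Q|)|m|$, and the claim follows.

*Case where $B\ne Q$.* Fix $s$, and let $F_J(t)$ be the number of entries of a tuple $J$ whose $s$-th coordinate is at most $t$. We have $W^s(J)=\int F_J(d-F_J)\,dt$ and $F_{I_1}+F_{I_2}=F_I+F_{I'}$. Therefore
$$W^s(I_1)+W^s(I_2)-2W^s(I)=\frac12\int(F_I-F_{I'})^2-\frac12\int(F_{I_1}-F_{I_2})^2.$$
The first integral is at most $d^2m_s$. It vanishes for $s\notin S$, and is at most $\gamma_s/4$ for $s\in S$.

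For $s\in S$, the gaps of $I$ and $I'$ overlap in an interval of length at least $3\gamma_s/4$. On this interval $F_{I_2}-F_{I_1}=2|B\setminus Q|\ge2$, so the second integral is at least $3\gamma_s$. Summing over $s$ gives $W_1+W_2\le2W-\gamma$. This proves the claim.

The claim implies $(1+W_1)(1+W_2)\le(1-c^2/4)(1+W)^2$. Choose $\alpha>0$ with $\kappa+\alpha\log(1-c^2/4)<0$. For $\theta>0$ the function
$$f_\theta=f-\alpha\log(1+W)-\theta W$$
attains its maximum, because $f=o(W)$. If $W(I)\ge r/c$, then $2f_\theta(I)<f_\theta(I_1)+f_\theta(I_2)$. So the maximum is attained at a tuple with $W<r/c$.

Up to translation there are finitely many such tuples. Hence $f_\theta$ has an upper bound independent of $\theta$. Let $\theta\to0$ and take $I=(m,0,\dots,0)$, with $m\in\mathbb Z^r$ arbitrary. ∎

## 4. A criterion for translations

We call $u\in\mathrm{Bir}(X)$ a *translation* if a birational map $X\dashrightarrow\mathbb A^1\times Z'$ conjugates it to $(x+1,w)$. We call $(u,v)$ a *standard pair* if a birational map $X\dashrightarrow\mathbb A^2\times Z$ conjugates $u$ to $(x+1,y,z)$ and $v$ to $(x,y+1,z)$.

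**Proposition 4.1.** *Let $X$ be a variety over $k$, with function field $K$. Let $\rho:\mathrm{SL}_3(\mathbb Q)\to\mathrm{Bir}(X)$ be a non-trivial homomorphism such that $\lambda(\rho(s_p))=1$ for every prime $p$. Put $u=\rho(e_{10})$ and $v=\rho(e_{20})$. Then $u$ is a translation. If $v$ acts non-trivially on the field $K^u$ of invariants of $u$, then $(u,v)$ is a standard pair.*

The dimension count in Step 3 adapts one used by Urech for polynomial automorphisms ([Ur]).

*Proof.* **Step 1: removing the invariants.** Let $k_q\subset K$ be the field of functions with finite $\Gamma_q$-orbit. It is algebraically closed in $K$, and $k_{q'}\subset k_q$ when $q$ divides $q'$. Choose $q$ so that $k_q$ has minimal transcendence degree, and put $\Gamma=\Gamma_q$.

Then $k_{q'}=k_q$ for all multiples $q'$ of $q$, so $\mathrm{SL}_3(\mathbb Q)$ preserves $k_q$. This field is finitely generated over $k$, so $u$ has finite order on it. Since $\mathrm{SL}_3(\mathbb Q)$ is simple, it acts trivially on $k_q$.

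Let $\Omega$ be an algebraic closure of $k_q$. Then $K\otimes_{k_q}\Omega$ is the function field of a smooth projective $\Omega$-variety $X_1$, of some dimension $d\ge1$. The group $\mathrm{SL}_3(\mathbb Q)$ acts birationally on $X_1$, and
$$\text{every function on }X_1\text{ with finite }\Gamma\text{-orbit is constant.}\tag{4.1}$$

We still have $\lambda(\rho(s_p))=1$ on $X_1$. Indeed, choose a model on which $k_q\subset K$ comes from a morphism $\pi$ to a projective variety with an ample divisor $H_0$. The degree of $g$ on the generic fibre is proportional to $g^*H\cdot H^{d-1}\cdot(\pi^*H_0)^{\dim X-d}$, which is $O(\deg g)$. In Steps 2 and 3, divisors and degrees refer to $X_1$.

**Step 2: a good model.** The group $\Gamma$ acts on the Albanese variety of $X_1$. Apply (F) first to the linear parts and then to the translations: this action has finite image. By (4.1) the Albanese variety is trivial. So $\mathrm{Pic}(X_1)$ is finitely generated, and numerically trivial divisors are torsion in it.

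A birational action of a group with property (T) is conjugate to an action by pseudo-automorphisms, that is, isomorphisms in codimension one, on a dense open subset of a projective variety ([CC1, Theorem A]). Normalise, pass to the smooth locus and resolve the remaining singularities. We may then assume that $\Gamma$ acts in this way on an open subset $X^\circ\subset X_1$.

The group $\mathcal O(X^\circ)^*/\Omega^*$ is finitely generated. By (F), a finite index subgroup of $\Gamma$ acts on each unit through a character, and this character has finite image. By (4.1) all units are constant. Hence the prime divisors $B_1,\dots,B_\ell$ contained in $X_1\setminus X^\circ$ are numerically independent.

By (F) again, a positive power $u_0$ of $u$ acts trivially on $\mathrm{Pic}(X^\circ)$. Choose a rational function $h$ with $\mathrm{div}\,h=u_0^*H-H$ on $X^\circ$. The operator $\Theta\varphi=h\cdot(\varphi\circ u_0)$ is $\Omega$-linear. For $m\ge0$ and $0\ne\varphi\in H^0(X_1,H)$ we have
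$$\mathrm{div}(\Theta^m\varphi)+H=(u_0^m)^*(\mathrm{div}\,\varphi+H)\quad\text{on }X^\circ.$$
On $X_1$ the left side is therefore $D+\sum n_iB_i$, where $D$ is effective and $D\cdot H^{d-1}\le\deg u_0^m$.

The norm of an effective numerical class is bounded by a constant times its degree. Since $\sum n_iB_i\equiv H-D$ and the $B_i$ are independent, we get $|n_i|=O(\deg u_0^m)$. As $h^0(X_1,H+j\sum B_i)=O(j^d)$, it follows that
$$\dim\,\mathrm{span}\{\Theta^m\varphi\mid m\ge0,\ \deg u_0^m\le\delta\}=O(\delta^d).\tag{4.2}$$

**Step 3: the degrees are bounded.** Take distinct primes $p_1,\dots,p_r$, with $r>2d\alpha$ and $\alpha=\alpha(d)$. For $a\in\{0,\dots,N\}^r$ put
$$t=\prod_j\rho(s_{p_j})^{a_j},\qquad m=\prod_jp_j^{3a_j}.$$
Then $u_0^m=tu_0t^{-1}$, and Proposition 3.2 gives $\deg u_0^m=O(N^{2\alpha})$.

There are $(N+1)^r$ distinct exponents $m$. By (4.2), the corresponding functions $\Theta^m\varphi$ span a space of dimension $O(N^{2d\alpha})$. For large $N$ they are linearly dependent, so $\varphi$ is killed by a non-zero polynomial in $\Theta$.

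Thus a basis $(\varphi_i)$ of $H^0(X_1,H)$ lies in a finite-dimensional $\Theta$-stable space. The map $u_0^m$ has homogeneous coordinates $(\Theta^m\varphi_i)$, so its degree is bounded independently of $m$. The element $v$ is conjugate to $u$ and commutes with it. By (2.1), the group generated by $u$ and $v$ has bounded degree.

**Step 4: unipotence.** By Weil's regularisation theorem ([We]; see also [Ca]), this group is Zariski dense in a commutative algebraic group $A$ acting faithfully on a model of $X_1$.

For a prime $p$ put $t=\rho(s_ps'_p)$. The identity $tgt^{-1}=g^{p^3}$ holds on the group generated by $u,v$, hence on $A$ by density. So $A$ has no torsion, and is a vector group.

A connected unipotent group preserves a dense affine open subset ([Ro]), and it acts locally unipotently on its coordinate ring. Let $R\subset K$ be the ring of functions killed by powers of both $u-1$ and $v-1$. Its formation commutes with the extension $k_q\subset\Omega$. Hence $K=\mathrm{Frac}\,R$.

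**Step 5: coordinates.** The operators $\partial=\log u$ and $\partial'=\log v$ are commuting locally nilpotent derivations of $R$. Their common kernel is the field $E=K^{u,v}$.

Put $R_0=\ker\partial$, and choose $\xi\in R$ with $\partial\xi\ne0=\partial^2\xi$. The ring $R[1/\partial\xi]$ is a polynomial ring in $\xi/\partial\xi$ over $R_0[1/\partial\xi]$. So $u$ is a translation and $K^u=\mathrm{Frac}\,R_0$.

Suppose that $v$ acts non-trivially on $K^u$. Since $E$ is a field, there is $y\in R_0$ with $\partial'y=1$, and then $R_0=E[y]$. The non-zero ideal $\partial R\cap R_0$ of $E[y]$ is stable under $\partial'$, so it contains $1$. Choose $x\in R$ with $\partial x=1$. We have $\partial'x\in E[y]$, and after subtracting a primitive we may assume $\partial'x=0$. Then $R=E[x,y]$ and the pair is standard. ∎

## 5. Centralisers of translations and difference equations

In this section "definable" means definable by a formula of group theory, with the indicated parameters, which depends neither on $X$ nor on $k$.

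### 5.1. Case of one translation

Let $u=(x+1,w)$ act on $\mathbb A^1\times Z'$, and let $L=k(Z')$. Put $\tau_f=(x+f(w),w)$ for $f\in L$, and $\mathrm T=\{\tau_f\mid f\in L\}$. In the plane, the centraliser below is computed in [BD] and [CD].

**Lemma 5.1.** *We have*
$$\mathrm C(u)=\{(x+f(w),\phi(w))\mid f\in L,\ \phi\in\mathrm{Bir}(Z')\}.$$
*The group $\mathrm T$, its structure as the field $L$, and the action of $\mathrm C(u)$ on $L$ are definable from $u$.*

*Proof.* If $g$ commutes with $u$, it preserves the field $L$ of $u$-invariants, and $x\circ g-x$ is $u$-invariant. This gives $\mathrm C(u)$. Its action on $L$ is expressed by $g^{-1}\tau_bg=\tau_{b\circ\phi}$.

The elements of $\mathrm T$ are exactly those of $\mathrm C(u)$ which commute with all their conjugates in $\mathrm C(u)$. Indeed, such an element commutes with its commutator with each $\tau_b$. So $\beta=b\circ\phi-b$ is $\phi$-invariant for every $b$. Applied to $b^2$, this says that $2\beta b+\beta^2$ is invariant, whence $2\beta^2=0$. Thus $\phi=\mathrm{id}$.

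If $g$ normalises $\mathrm T$, then it preserves $L$, and $a=x\circ g\circ u-x\circ g$ lies in $L$. The function $x\circ g-ax$ is then $u$-invariant. So the normaliser of $\mathrm T$ is
$$\mathrm N=\{(a(w)x+f(w),\phi(w))\},\qquad \mathrm N/\mathrm T\simeq L^*\rtimes\mathrm{Bir}(Z').$$

The elements of $L^*$ are exactly those of $\mathrm N/\mathrm T$ which commute with all their conjugates. Indeed, for such an element and $b\ne0,-1$, the functions $\beta=(b\circ\phi)/b$ and $\beta'=(b\circ\phi+1)/(b+1)$ are $\phi$-invariant. They satisfy $(\beta-\beta')b=\beta'-1$. Either $b=(\beta'-1)/(\beta-\beta')$ or $\beta=\beta'=1$, and in both cases $b$ is invariant.

Hence the group of maps $(a(w)x+f(w),w)$ is definable. For $a\ne0$ we have $\tau_{ab}=g\tau_bg^{-1}$, where $g$ is any element of this group with $gug^{-1}=\tau_a$. This defines multiplication, and addition is composition. ∎

### 5.2. Case of a standard pair

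Let $(u,v)$ be standard and $E=k(Z)$, so that $L=E(y)$. For $a\in E$ put $\Delta_af=f(y+a)-f(y)$. The equation in (i) below occurs in Cerveau and Déserti's computation of the centraliser of $(x+1/y,y+1)$ ([CD, §5.3]).

**Lemma 5.2.**

*(i) An element $a\in E$ is an integer if and only if $\Delta_1f=\frac1{y+a}-\frac1y$ has a solution $f\in E(y)$.*

*(ii) We have $E[y]=\bigcap_{a\in E^*}\Delta_aE(y)$.*

*Proof.* Let $a\neq0$, and suppose that $f$ has a pole in a coset $b+a\mathbb Z\subset\overline E$. Let $b+ia$ and $b+ja$, with $i\le j$, be its extreme poles in this coset. Then $\Delta_af$ has the two distinct poles $b+(i-1)a$ and $b+ja$.

In (i), if $a\notin\mathbb Z$, the right side has exactly one pole in $\mathbb Z$, so there is no solution. If $a\in\mathbb Z$, a telescoping sum gives one.

In (ii), each $\Delta_a$ maps $E[y]$ onto itself. Conversely, given $h\in E(y)$, choose a positive integer $a$ such that no two distinct poles of $h$ are congruent modulo $a\mathbb Z$. If $h=\Delta_af$, then $f$ has no finite pole, and $h$ is a polynomial. ∎

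Let $E_0\subset E$ be the fixed field of $\mathrm C(u)$ in $L$. It contains $k$. The use of polynomials to code finite sets goes back to Bauval ([Ba]).

**Proposition 5.3.** *For every weak second-order sentence $\psi$ about a field with a distinguished subfield, there is a formula $\psi^*(u,v)$ which holds for a standard pair if and only if $(E,E_0)$ satisfies $\psi$.*

*Proof.* By Lemma 5.1, the fields $L$, $E=L^v$ and $E_0$ are definable. The equation $y\circ v=y+1$ determines $y$ up to addition of an element of $E$, and any choice will do.

For $a\in E$, the shift $y\mapsto y+a$ is induced by those elements of $\mathrm C(u)$ which fix $E$ pointwise and send $y$ to $y+a$. By Lemma 5.2, $\mathbb Z$ and $E[y]$ are definable. So are $\mathbb N$, by the four squares theorem, and evaluation, since $f(a)=b$ means $f-b\in(y-a)E[y]$.

By interpolation, the finite subsets of $E^r$ are exactly the sets
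$$\{(f_1(i),\dots,f_r(i))\mid i\in\mathbb N,\ i<N\},\qquad f_j\in E[y],\ N\in\mathbb N.$$
Replace each quantifier over finite sets by quantifiers over $f_1,\dots,f_r,N$. ∎

### 5.3. Standard pairs are definable

For a standard pair, $\mathrm{SL}_3(E)$ acts birationally on $\mathbb P^2\times Z$. Call this action $\rho$. Take as auxiliary parameters the images of the signed permutation matrices of determinant $1$, together with $\mu=(xy,y,z)$.

Each $\rho(e_{ij}(a))$ is conjugate to $\tau_{\pm a}$ by one of these parameters. Each matrix is a product of a bounded number of elementary matrices. So the graph of $\rho$ is definable.

Now let $u,v$ be arbitrary elements of $\mathrm{Bir}(X)$. Let $\mathrm{St}(u,v)$ be the formula stating that there are auxiliary parameters for which the following hold.

- (a) The formulas of Lemma 5.1 define a field $L$, with unit $u$ and with composition as addition. Conjugation by $v$ is a non-trivial automorphism of $L$. Call its fixed field $E$.
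- (b) The formula used above for $\mathbb N$ defines a subset of $E$ which contains $0$, is stable under adding $1$, and does not contain $-1$.
- (c) The formula for $\rho$ defines a homomorphism $\mathrm{SL}_3(E)\to\mathrm{Bir}(X)$ with $\rho(e_{10})=u$ and $\rho(e_{20})=v$.
- (d) For every $a\in E^*$, the element $\mu$ commutes with $\rho(s_a)$, and $\mu\rho(s'_a)\mu^{-1}=\rho(s_as'_a)$.

Condition (d) expresses the distortion of diagonal maps by monomial maps, studied in [CC2].

**Theorem 5.4.** *For every variety $X$, the formula $\mathrm{St}(u,v)$ holds in $\mathrm{Bir}(X)$ if and only if $(u,v)$ is a standard pair.*

*Proof.* A standard pair satisfies (a)–(d). Conversely, assume these conditions. By (b), $E$ has characteristic zero. By (a) and (c), $\rho$ is non-trivial on $\mathrm{SL}_3(\mathbb Q)$.

By (d), $\rho(s_p^Ns'_p)$ is conjugate to $\rho(s'_p)$ for every $N\geq 1$. Hence
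$$\lambda(\rho(s_p))^N\le\lambda(\rho(s'_p))\,\lambda(\rho(s'_p)^{-1}),$$
which forces $\lambda(\rho(s_p))=1$.

By Proposition 4.1, $u$ is a translation. Lemma 5.1 now identifies the field in (a) with $k(X)^u$, so $v$ acts non-trivially on this field. The second assertion of Proposition 4.1 concludes the proof. ∎

## 6. Elementary equivalence

In weak second-order logic a field of characteristic zero defines $\mathbb N$, finite sequences, and their sums and products. One can therefore quantify over polynomials with coefficients in a definable subfield. In particular one can express algebraic independence, and generation, over such a subfield.

### 6.1. Case of an algebraically closed field

*Proof of Theorems A and B.* Let $E$ be finitely generated over an algebraically closed field $k$. Then $k$ is the set of elements of $E$ which are $m$-th powers for every $m\ge1$. This is a weak second-order definition.

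Let $\psi_n$ say that $E$ is purely transcendental of degree $n-2$ over this subfield. By Theorem 5.4 and Proposition 5.3, the sentence
$$\Phi_n:\quad\exists u\,\exists v\ \big(\mathrm{St}(u,v)\wedge\psi_n^*(u,v)\big)$$
proves Theorem A.

For Theorem B, write $k(Y)=k(t_1,\dots,t_e,t)$, with $t_1,\dots,t_e$ algebraically independent. Let $F(c;t_1,\dots,t_e,t)=0$ be an irreducible relation, where $c$ is its tuple of coefficients. Let $\psi_Y$ say that there are a tuple $c'$ in $k$ and elements $t'_1,\dots,t'_e,t'$ of $E$ such that:

- $c\mapsto c'$ extends to an isomorphism $\mathbb Q(c)\to\mathbb Q(c')$;
- the $t'_i$ are algebraically independent over $k$, and $E=k(t'_1,\dots,t'_e,t')$;
- $F(c';t'_1,\dots,t'_e,t')=0$.

The first condition is expressible: $c'$ must satisfy finitely many generators of the ideal of $c$ over $\mathbb Q$, and have the same transcendence degree as $c$.

The isomorphism $\mathbb Q(c)\to\mathbb Q(c')$ extends to an automorphism $\sigma$ of $k$. Hence $\psi_Y$ holds exactly when $E$ is $k$-isomorphic to some $k(Y^\sigma)$. Define $\Phi_Y$ from $\psi_Y$ as above. ∎

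**Remark 6.1.** Theorem A needs a hypothesis on the ground field. If $Y$ is a complex curve of genus at least two without non-trivial automorphisms, then $\mathrm{Bir}(Y\times\mathbb P^n)\simeq\mathrm{Cr}_n(\mathbb C(Y))$.

### 6.2. Case of Cremona groups over arbitrary fields

*Proof of Theorem C.* An element of $\mathrm{Cr}_n(k)$ is given by finite lists of coefficients. Equality and composition are weak second-order definable in these terms, uniformly in $k$. This proves that the condition is sufficient.

Conversely, suppose that the groups are elementarily equivalent, and let $\psi$ be a weak second-order sentence true in $k$. For the usual standard pair of $\mathrm{Cr}_n(k)$ we have $E=k(x_3,\dots,x_n)$. Also $E_0=k$, because $\mathrm C(u)$ contains the translations of all the coordinates.

So $\mathrm{Cr}_n(k)$ satisfies a sentence stating that, for some standard pair, $E_0$ satisfies $\psi$ and $E$ is purely transcendental of degree $n-2$ over $E_0$. The same sentence holds in $\mathrm{Cr}_m(l)$. Hence $l(x_1,\dots,x_m)$ is purely transcendental of degree $n$ over a field $E_0\supset l$ satisfying $\psi$.

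It follows that $m\ge n$, and by symmetry $m=n$. Then $E_0$ is algebraic over $l$, so $E_0=l$. Thus $l$ satisfies $\psi$. ∎

**Example 6.2.** The existence of a transcendental element is a weak second-order property. Hence $\mathrm{Cr}_n(\overline{\mathbb Q})$ and $\mathrm{Cr}_n(\mathbb C)$ are not elementarily equivalent, although $\mathrm{PGL}_{n+1}(\overline{\mathbb Q})$ and $\mathrm{PGL}_{n+1}(\mathbb C)$ are.

## 7. Equations in Cremona groups

Fix $n\ge2$. Write $z=(x_3,\dots,x_n)$ and $\Lambda=\mathrm{SL}_{n+1}(\mathbb Z)$. No algorithm decides whether a polynomial $P\in\mathbb Z[T_1,\dots,T_r]$ has an integer zero ([Mat]). We reduce this problem to those of Theorem D.

### 7.1. The system of equations

By Lemma 5.1, the common centraliser in $\mathrm{Cr}_n(k)$ of the $e_{1j}$ ($j\ne1$) and the $e_{j0}$ ($j\ge3$) is $\{\tau_f\mid f\in k(y)\}$. We impose these commutation equations on every unknown, and regard the unknown as an element of $k(y)$.

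The maps $\omega=(-y,x,z)$ and $\iota=(x/y,-1/y,z/y)$ come from $\Lambda$. For $b\in k$ we have $\omega\tau_b\omega^{-1}=(x,y+b,z)$, and conjugation by this map turns $f(y)$ into $f(y+b)$. Moreover
$$\iota^{-1}\tau_f\,\iota=\tau_{f^\sharp},\qquad\text{where }f^\sharp(y)=y\,f(-1/y).$$

Thus sums, differences, $f^\sharp$ and $\Delta_bf$ are given by group words. So is the product of two constants, since $ab=\Delta_b(a^\sharp)$. The functions $1$ and $y$ correspond to $e_{10}$ and $e_{12}$. The following is therefore a system of group equations in the unknowns $g,a_i,f_i$:
$$(\Sigma_P)\qquad\Delta_1g=2y+1,\qquad\Delta_1a_i=0,\qquad\Delta_1f_i=\Delta_{a_i}(g^\sharp),\qquad P(a_1,\dots,a_r)=0.$$

The first equation gives $g=y^2+c$ with $c\in k$, so $g^\sharp=1/y+cy$. The second gives $a_i\in k$. The third becomes
$$\Delta_1(f_i-ca_iy)=\frac1{y+a_i}-\frac1y.$$
By Lemma 5.2, $\Sigma_P$ has a solution in $\mathrm{Cr}_n(k)$ if and only if $P$ has an integer zero. This proves Theorem D(1).

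### 7.2. Removing the coefficients

**Lemma 7.1.** *A homomorphism $\rho:\Lambda\to\mathrm{Cr}_n(\mathbb C)$ with infinite image is conjugate to the standard projective action or to its contragredient.*

*Proof.* By the normal subgroup theorem, $\rho$ is injective on a finite index subgroup. A faithful birational action of such a subgroup in dimension $n$ is conjugate to a projective linear action ([CX]).

By superrigidity ([Mar]), after a further conjugation $\rho$ agrees with one of the two stated actions, say $\pi$, on a normal subgroup $\Lambda'$ of finite index. For $\gamma\in\Lambda$, the map $\pi(\gamma)^{-1}\rho(\gamma)$ centralises $\pi(\Lambda')$, which contains non-zero powers of all the $e_{ij}$.

A map commuting with powers of all the $e_{j0}$ is a translation of $\mathbb A^n$ by a constant vector. If it also commutes with powers of the $e_{ij}$ for $i,j\ge1$, it is the identity. ∎

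There is an integer $J=J(n)$ such that every finite subgroup of $\mathrm{Cr}_n(\mathbb C)$ has a normal abelian subgroup of index at most $J$ ([PS, Bi]). Put $N=J!$ and $M=2N$. The group $\Lambda_M=\mathrm{SL}_{n+1}(\mathbb Z[1/M])$ is finitely presented ([BS]). It is generated by elementary matrices, and hence normally generated by $e_{10}$. It contains
$$\delta=\mathrm{diag}(\tfrac12,2^n,\tfrac12,\dots,\tfrac12),\qquad\varepsilon=\mathrm{diag}(-1,1,-1,1,\dots,1).$$

Define $G_P$ by adjoining to $\Lambda_M$ one generator $\xi$ for each unknown of $\Sigma_P$. The relations are the equations of $\Sigma_P$, including the commutation equations, and for each new generator
$$\delta\xi\delta^{-1}=\xi^{2^{n+1}},\qquad\varepsilon\xi\varepsilon^{-1}=\xi^{-1}.\tag{7.1}$$
This finite presentation is computable from $P$.

Every $\tau_f$ with $f\in k(y)$ satisfies (7.1). So if $P$ has an integer zero, $G_P$ has a non-trivial homomorphism to $\mathrm{Cr}_n(k)$.

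Conversely, let $\rho:G_P\to\mathrm{Cr}_n(k)$ be a homomorphism. Its image is defined over a finitely generated field, so we may assume $k=\mathbb C$.

*Case where $\rho(\Lambda)$ is finite.* The images of $e_{12}^N$ and $e_{20}^N$ commute, so $\rho(e_{10})^{N^2}=1$. In $\Lambda_M$ the element $e_{10}$ is conjugate to $e_{10}^{M^2}$. Hence $\rho(e_{10})=1$, and $\rho$ is trivial on $\Lambda_M$. By (7.1), the order of each $\rho(\xi)$ divides both $2^{n+1}-1$ and $2$. Thus $\rho$ is trivial.

*Case where $\rho(\Lambda)$ is infinite.* Apply Lemma 7.1, and suppose first that $\rho(e_{ij})=e_{ji}^{-1}$ for all $i\ne j$. The generator $\xi$ corresponding to $g$ commutes with all the $e_{1j}$ and satisfies
$$e_{20}^{-1}\,\xi\,e_{20}\,\xi^{-1}=e_{12}^2\,e_{10}.$$
So $\rho(\xi)$ commutes with all the $e_{j1}$, and is a translation by a constant vector in the chart $x_1=1$. In this chart the image of the left side fixes the coordinate $x_2$, whereas the image of the right side sends it to $x_2-2$. This is impossible.

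Hence, up to conjugation, $\rho$ is standard on $\Lambda$. The elements $\rho(\xi)$ then solve $\Sigma_P$, and $P$ has an integer zero.

We have shown that $G_P$ has a non-trivial homomorphism to $\mathrm{Cr}_n(k)$ exactly when $P$ has an integer zero. This proves Theorem D(2). The triviality of all such homomorphisms is a universal sentence without parameters, so we also obtain:

**Corollary 7.2.** *For $n\ge2$, the universal theory of $\mathrm{Cr}_n(k)$ is undecidable.*

## 8. Summary

The table compares Cremona groups with their linear subgroups, for $n\ge2$ and $k$ algebraically closed of characteristic zero. The middle column follows from the completeness and decidability of the theory of such fields.

| | $\mathrm{PGL}_{n+1}(k)$ | $\mathrm{Cr}_n(k)$ |
|---|---|---|
| Dependence of the theory on $k$ | none | through the weak second-order theory of $k$ (§6.2) |
| Equations with coefficients in $\mathrm{PGL}_{n+1}(\mathbb Z)$ | decidable | undecidable (§7.1) |
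| Existence of a non-trivial homomorphism from a finitely presented group | decidable | undecidable (§7.2) |
| Universal theory | decidable | undecidable (§7.2) |

Among all the groups $\mathrm{Bir}(X)$ over $k$, each $\mathrm{Bir}(Y\times\mathbb P^2)$ is singled out by one sentence (§6.1). The proofs use $\mathrm{SL}_3$ and characteristic zero. They do not cover general ruled varieties $Y\times\mathbb P^1$, or fields of positive characteristic.

## References

[Ba] A. Bauval, *Polynomial rings and weak second-order logic*, J. Symbolic Logic 50 (1985).

[Bi] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[BD] J. Blanc, J. Déserti, *Degree growth of birational maps of the plane*, Ann. Sc. Norm. Super. Pisa 14 (2015).

[BS] A. Borel, J.-P. Serre, *Cohomologie d'immeubles et de groupes S-arithmétiques*, Topology 15 (1976).

[BH] P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).

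[Ca] S. Cantat, *Morphisms between Cremona groups, and characterization of rational varieties*, Compos. Math. 150 (2014).

[CC1] S. Cantat, Y. de Cornulier, *Commensurating actions of birational groups and groups of pseudo-automorphisms*, J. Éc. polytech. Math. 6 (2019).

[CC2] S. Cantat, Y. de Cornulier, *Distortion in Cremona groups*, Ann. Sc. Norm. Super. Pisa 20 (2020).

[CX] S. Cantat, J. Xie, *Algebraic actions of discrete groups: the p-adic method*, Acta Math. 220 (2018).

[CD] D. Cerveau, J. Déserti, *Centralisateurs dans le groupe de Jonquières*, Michigan Math. J. 61 (2012).

[Co] Y. Cornulier, *Sofic profile and computability of Cremona groups*, Michigan Math. J. 62 (2013).

[Da] N.-B. Dang, *Degrees of iterates of rational maps on normal projective varieties*, Proc. Lond. Math. Soc. 121 (2020).

[Fi] R. Filipkiewicz, *Isomorphisms between diffeomorphism groups*, Ergodic Theory Dynam. Systems 2 (1982).

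[Ho] A. J. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).

[Hu] F. Hu, *Degree growth of rational and meromorphic self-maps*, arXiv:2610.18094.

[HJ] F. Hu, C. Jiang, *Uniform Turán estimates and sharp bounds for degree and mixed orbit growth*, arXiv:2609.29877.

[KKN] S.-h. Kim, T. Koberda, J. de la Nuez González, *First order rigidity of homeomorphism groups of manifolds*, arXiv:2302.01481.

[Mal] A. I. Mal'cev, *Elementary properties of linear groups* (1961), in *The Metamathematics of Algebraic Systems*, North-Holland, 1971.

[Mar] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mat] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

[Mu1] K. Murota, *Matrices and Matroids for Systems Analysis*, Springer, 2000.

[Mu2] K. Murota, *Multiple exchange property for M♮-concave functions and valuated matroids*, arXiv:1608.07021.

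[PS] Yu. Prokhorov, C. Shramov, *Jordan property for Cremona groups*, Amer. J. Math. 138 (2016).

[RUS] A. Regeta, C. Urech, I. van Santen, *Group theoretical characterizations of rationality*, arXiv:2409.07864.

[Ro] M. Rosenlicht, *Some basic theorems on algebraic groups*, Amer. J. Math. 78 (1956).

[Ur] C. Urech, *Remarks on the degree growth of birational transformations*, Math. Res. Lett. 25 (2018).

[We] A. Weil, *On algebraic groups of transformations*, Amer. J. Math. 77 (1955).

[Wh] J. V. Whittaker, *On isomorphic groups and homeomorphic spaces*, Ann. of Math. 78 (1963).
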